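# Canonical pencils of genus four and canonical maps of degree three and five, with unbounded geometric genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct surfaces of general type with arbitrarily large geometric genus whose canonical map is composed with a pencil of curves of genus 4. We also construct such surfaces whose canonical map has degree 3, or degree 5, onto a rational normal scroll. Thus surfaces with canonical map of odd degree greater than 1 do not have bounded invariants.

## 1. Introduction

Let $S$ be a minimal complex surface of general type with $p_g\ge 2$. Since Beauville's paper [Be], a basic problem has been to decide which behaviours of the canonical map persist as $p_g\to\infty$.

**Canonical pencils.** Suppose the canonical map is composed with a pencil of curves of genus $g$, with base of genus $b$.

- Beauville [Be] proved that $g\le5$ for $p_g$ large.
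- Xiao [X1] proved that either $b=q=1$, or $b=0$ and $q\le 2$.
- Xiao conjectured that $g\le4$ for $p_g$ large. By work of Sun [Su] and Chen [Ch], corrected and completed by Benammar Ammar, Chen and Grieve [BCG], $g=5$ forces $p_g\le52$.

Unbounded families are known for $g=2,3$ (see [Be], [Su], [Ch]). Larger genera occur for small $p_g$ [CC]. To my knowledge, no unbounded family with $g=4$ was known.

**Theorem A.**

1. For every $n\ge1$ there is a minimal surface of general type with $q=1$, $p_g=2n$ and $K^2=16n$ whose canonical map is composed with its Albanese fibration, and this fibration has genus 4.
2. For each $q\in\{0,1,2\}$ there are minimal surfaces of general type with irregularity $q$ and arbitrarily large $p_g$ whose canonical map is composed with a rational pencil of curves of genus 4.

So the bound conjectured by Xiao is sharp, for every pair $(b,q)$ allowed by [X1]. With the results above, the genera that occur for arbitrarily large $p_g$ are exactly 2, 3 and 4.

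**Generically finite canonical maps.** Suppose the canonical map has degree $d$ onto a surface. Then $d\le8$ for $p_g$ large ([Be], [X2]), and unbounded families are known for $d=2,4,6,8$ (see [MP]). For odd $d>1$ only sporadic examples were known.

Mendes Lopes and Pardini ask whether the invariants are bounded when $d=3,5,7$ and the image has $p_g=0$ [MP, Question 5.1]. Mendes Lopes, Pardini and Pignatelli [MPP] proved that $p_g\le d+2$ if $d>1$ is odd, the image is ruled by lines and the general canonical curve is smooth. They suggest that boundedness could hold for all odd $d>1$. It does not.

**Theorem B.** Let $d\in\{3,5\}$. For every $n\ge3$ there is a minimal surface of general type with $q=2$ and $p_g=dn-2$ whose canonical map has degree $d$ onto a smooth rational normal scroll. There are also regular surfaces with such a canonical map and arbitrarily large $p_g$.

This answers Question 5.1 of [MP] for $d=3$ and $d=5$. The case $d=7$ is not settled here.

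**Method and credits.** Our construction has features in common with Rito's work on the bicanonical map [Ri]. There the map factors through a double cover because one eigenspace of sections vanishes. The vanishing comes from a non-negligible singularity of a branch curve that lies in four fibres of a pencil, so that the cover maps to an elliptic curve.

We work with the canonical map and with cyclic covers of degree 6 and 3. Our branch curves lie in three fibres of a pencil, in two different ways, so each cover has two independent maps to an elliptic curve. These maps split off trivial summands of the Hodge bundle. After a suitable base change or twist, those summands carry no canonical sections.

The fibres of our first family are the curves $z^6=x(x-1)(x-\lambda)$. Their large fixed part is known from the work of Möller [Mö] and Forni–Matheus [FM], and they are special members of the family of Pirola [Pi]. Lemma 1 is a form of Fujita's splitting [Fu]. The passage from one irregular fibration to an unbounded sequence is modelled on Beauville's construction (see [MP, §3.1]). Removing the irregularity by a $\mathbb Z/3$-quotient is an idea of Ciliberto, Pardini and Tovena [CPT].

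## 2. Preliminaries

Put $\zeta=e^{2\pi i/3}$. A *fibration* $f:X\to B$ is a surjective morphism with connected fibres from a smooth projective surface to a smooth curve. Its *Hodge bundle* $V=f_*\omega_{X/B}$ does not depend on the smooth model of $X$. Relative duality gives $V^*=R^1f_*\mathcal O_X$, and

$$H^0(K_X)=H^0(V\otimes\omega_B),\qquad 0\to H^1(\mathcal O_B)\to H^1(\mathcal O_X)\to H^0(V^*)\to0. \tag{1}$$

In fibre genus $\ge2$, birational automorphisms preserving the fibration act biregularly on the relatively minimal model. We use three further standard facts.

**Base change.** Let $\psi:B'\to B$ be a finite map of smooth curves, and suppose $f$ is smooth over its branch points. Then $X\times_BB'$ is smooth and has Hodge bundle $\psi^*V$.

**Quotients.** Let a finite group $G$ act compatibly on $X$ and $B$. Let $\pi:B\to B/G$ be the quotient map, and let $h:S\to B/G$ be the fibration on a resolution $S$ of $X/G$. Quotient singularities are rational, so

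$$h_*\omega_S=(\pi_*f_*\omega_X)^G,\qquad H^1(\mathcal O_S)=H^1(\mathcal O_X)^G. \tag{2}$$

Suppose $G$ acts faithfully on $B$ and $\pi$ has $r$ branch points. Then the general fibres of $h$ are fibres of $f$. For a $G$-linearized line bundle $N$ on $B$,

$$\deg(\pi_*N)^G\ \ge\ \frac{\deg N}{|G|}-r, \tag{3}$$

because $\pi^*(\pi_*N)^G\to N$ vanishes to order less than $e$ at a point of ramification index $e$.

**Integrability.** A rational 2-form on a smooth surface is holomorphic on an open set if and only if it is locally square integrable there.

**Lemma 1.** Let $\eta_1,\dots,\eta_r$ be holomorphic 1-forms on $X$ whose restrictions to a general fibre $C$ are linearly independent. Then $V=\mathcal O_B^r\oplus A$. The $\eta_i$ give a frame of the first summand, and the general fibre of $A$ is

$$\Big\{\omega\in H^0(K_C):\ \int_C\omega\wedge\bar\eta_i=0\text{ for all }i\Big\}.$$

*Proof.* The $\eta_i$ define a map $\mathcal O_B^r\to V$. The classes $\bar\eta_j\in H^1(\mathcal O_X)$ give sections of $V^*$, hence a map $V\to\mathcal O_B^r$. The composite is a constant matrix. Up to a nonzero scalar it equals $(\int_C\eta_i\wedge\bar\eta_j)$, which is invertible. Take $A=\ker(V\to\mathcal O_B^r)$. ∎

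**Proposition 2.** Let $f:X\to\mathbb P^1$ be a fibration with

$$V=\mathcal O^2\oplus\mathcal O(a_1)\oplus\mathcal O(a_2),\qquad a_1,a_2\ge1.$$

Suppose that on a general fibre the forms spanning the last two summands have a ratio of degree $d$.

1. For every $n\ge3$ there is a surface of general type with $q=2$ and $p_g=(a_1+a_2)n-2$ whose canonical map has degree $d$ onto a smooth rational normal scroll.
2. Suppose also that an automorphism $\sigma$ of order 3 over $\mathbb P^1$ preserves the three displayed summands and acts on $\mathcal O^2$ by a scalar different from 1. Then there are regular surfaces of general type with such a canonical map and arbitrarily large $p_g$.

*Proof.* Choose a coordinate on $\mathbb P^1$ such that the fibres over $0$ and $\infty$ are smooth. Let $X_n$ be the base change by $\tau\mapsto\tau^n$. The direct image of $\omega_{X_n}$ is

$$\mathcal O(-2)^2\oplus\mathcal O(na_1-2)\oplus\mathcal O(na_2-2).$$

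Now (1) gives $p_g$ and $q$. The first summand has no sections and the other two are very ample. Hence the canonical map is a rational map over $\mathbb P^1$ to the ruled surface defined by the last two summands, followed by the embedding of that surface as a scroll. It has degree $d$ on a general fibre, so it has degree $d$. In particular $X_n$ is of general type.

For the second part let $3\mid n$, and let $S$ resolve the quotient of $X_n$ by $(\sigma,\ \tau\mapsto\zeta\tau)$. By (1) and (2), $q(S)=0$. By (2) and (3), the direct image of $\omega_S$ is the sum of a bundle without sections and two line bundles whose degrees tend to infinity with $n$. These line bundles give the same pencil on a general fibre as before, so the same argument applies. ∎

All these properties are birational, so they pass to minimal models.

## 3. The first family, and degree three

Put $k=s^3-1$ and $c=s^2+s+1$. Comparing coefficients of $x$ gives the identity

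$$\Phi(x):=4x^3+(3sx+k)^2=4(x+c)^3-3\big((s+2)x+(s+1)c\big)^2. \tag{4}$$

The discriminant of $\Phi$ is $432k^3$. Let $X\to\mathbb P^1_s$ be the relatively minimal fibration with general fibre

$$C_s:\quad z^6=\Phi(x).$$

For $k\neq0$ this cover of the $x$-line is totally ramified over the three roots of $\Phi$ and has three points over $\infty$. So it has genus 4, and a basis of its holomorphic forms is

$$\frac{dx}{z^3},\quad \frac{dx}{z^4},\quad \frac{dx}{z^5},\quad \frac{x\,dx}{z^5}.$$

The covering group splits the Hodge bundle as $V=V_3\oplus V_4\oplus V_5$, according to the power of $z$. The ranks are $1,1,2$. Let $\sigma$ be the automorphism $z\mapsto\zeta z$. It acts trivially on $V_3$, and by nontrivial scalars on $V_4$ and $V_5$.

Near $s=\infty$ put $x=s^2x'$ and $z=sz'$. The equation becomes

$$z'^6=4x'^3+(3x'+1-s^{-3})^2. \tag{5}$$

At $s=\infty$ this cubic is $(x'+1)^2(4x'+1)$. When $s^3=1$ we have $\Phi=x^2(4x+9s^2)$. Thus the cubic degenerates at exactly four points of $\mathbb P^1$. At each it has one double and one simple root, and its discriminant vanishes to order 3.

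**Proposition 3.** We have $V_3\cong\mathcal O(1)$, $V_4\cong\mathcal O(2)$ and $V_5\cong\mathcal O^2$. A frame of $V_5$ is

$$e_1=\frac{(sx+k)\,dx}{z^5},\qquad e_2=\frac{x\,dx}{z^5}.$$

*Proof.* By (4), the formulas

$$(P,Q)=\Big(\frac{x}{z^2},\frac{3sx+k}{z^3}\Big),\qquad (P,Q)=\Big(\frac{x+c}{z^2},\frac{(s+2)x+(s+1)c}{z^3}\Big)$$

define maps from $X$ to the elliptic curves $4P^3+Q^2=1$ and $4P^3-3Q^2=1$. They are morphisms, since the targets have genus one. On $C_s$ we have $6z^5dz=\Phi'dx$, and the pull-backs of $dP/Q$ are

$$\frac{(sx+k)\,dx}{z^5}\qquad\text{and}\qquad-\frac{((s+2)x+k)\,dx}{z^5}.$$

So $e_1,e_2$ are restrictions of holomorphic 1-forms on $X$. By Lemma 1 they frame a subbundle of $V$, which must be $V_5$.

By (2), $V_3=V^\sigma$ is the Hodge bundle of the elliptic fibration $y^2=\Phi(x)$, where $y=z^3$. Its minimal discriminant has degree $4\cdot3=12$, so $\deg V_3=1$.

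For $V_4$, note that for every separable cubic $\Phi$

$$\int_{\mathbb C}|\Phi(x)|^{-4/3}\,dA(x)=\text{const}\cdot|\operatorname{disc}\Phi|^{-1/3}.$$

Indeed, both sides are $SL_2(\mathbb C)$-invariant functions of the binary cubic, and both are multiplied by $|\lambda|^{-4/3}$ when $\Phi$ is multiplied by $\lambda$. These operations are transitive on separable binary cubics. Therefore

$$\|dx/z^4\|^2_{L^2(C_s)}=\text{const}\cdot|s^3-1|^{-1}. \tag{6}$$

For a rational function $r(s)$, the form $r(s)\,ds\wedge dx/z^4$ is thus holomorphic on $X$ if and only if $\int_{\mathbb C}|r|^2|s^3-1|^{-1}dA<\infty$. This holds exactly when $r$ is constant. So $h^0(V_4(-2))=1$ and $\deg V_4=2$. ∎

**Proof of Theorem B for $d=3$.** The ratio of $dx/z^3$ and $dx/z^4$ is $z$, which has degree 3 on $C_s$. Apply Proposition 2 with $(a_1,a_2)=(1,2)$. ∎

## 4. Canonical pencils of genus four

Let $\Gamma$ be the elliptic curve $w^2=s^3-1$, with origin at infinity. The double cover $\Gamma\to\mathbb P^1_s$ is branched exactly at the four points where the cubic degenerates. Let $Y\to\Gamma$ be the relatively minimal model of the pull-back of $X$, and let $W=W_3\oplus W_4\oplus W_5$ be its Hodge bundle.

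**Proposition 4.** The line bundle $W_3$ has degree 2. The bundle $W_4\oplus W_5$ is trivial, with frame $e_1$, $e_2$ and $e_3=w\,dx/z^4$. Moreover $K_Y^2=16$, and $Y$ contains no rational curve.

*Proof.* As before, $e_1,e_2$ frame $W_5$ by Lemma 1. The discriminant of $y^2=\Phi(x)$ now vanishes to order 6 at four points. These orders are less than 12, so the equations are still minimal and $\deg W_3=24/12=2$.

By (6), $e_3$ has constant nonzero $L^2$ norm on the fibres away from the four points. Let $t$ be a local coordinate centred at any point of $\Gamma$. Then $t^je_3\wedge dt$ is square integrable near the fibre $t=0$ if and only if $j\ge0$. Hence $e_3$ generates $W_4$ everywhere. It follows that $\chi(\mathcal O_Y)=\deg W=2$.

It remains to describe the four singular fibres. Near each of them, compactify the fibres of $z^6=\Phi(x)$, or of (5), in $\mathbb P(1,1,2)$, with $x$ of weight 2. The central fibre has one singular point, over the double root. The discriminant vanishes to order 6. So after completing the square and absorbing units, the total space near this point is

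$$\xi^2=z^6+t^6,$$

where $t$ is a coordinate on the base.

The weighted blow-up of $(\xi,z,t)$ with weights $(3,1,1)$ resolves this point. The exceptional curve is the smooth genus 2 curve $\xi^2=z^6+t^6$ in $\mathbb P(3,1,1)$. It has multiplicity one in the fibre and meets the two branches $\xi=\pm z^3$ of the old fibre transversally. The normalization of the old fibre is isomorphic to the smooth model of $z^6=x^2(x-1)$, which has genus 1.

So each singular fibre consists of a genus 2 curve and a genus 1 curve meeting in two nodes. Since the base is elliptic, $Y$ has no rational curves, and its topological Euler number is the total number of nodes, namely 8. Noether's formula gives $K_Y^2=24-8=16$. ∎

**Proof of Theorem A(1).** Choose an isogeny $\Gamma'\to\Gamma$ of degree $n$ and an isogeny $\pi:\Gamma''\to\Gamma'$ of degree 3. Let $p$ generate $\ker\pi$. The automorphism

$$(\sigma,\ \text{translation by }p)$$

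of $Y\times_\Gamma\Gamma''$ generates a free action of $\mathbb Z/3$. Let $h:S\to\Gamma'$ be the quotient. It is a fibration of genus 4, and $K_S^2=16\cdot3n/3=16n$.

The sheaf $\pi_*\mathcal O_{\Gamma''}$ is the sum of its invariant part $\mathcal O_{\Gamma'}$ and two nontrivial 3-torsion line bundles. Recall that $\sigma$ acts trivially on $W_3$ and multiplies each $e_i$ by a nontrivial cube root of unity. So (2) and Proposition 4 give

$$h_*\omega_S=L\oplus T_1\oplus T_2\oplus T_3.$$

Here $L$ is the pull-back of $W_3$, of degree $2n$, and the $T_i$ are nontrivial 3-torsion line bundles.

Hence $H^0(K_S)=H^0(\Gamma',L)$ has dimension $2n$, and the canonical map is $h$ followed by the map given by $|L|$. By (1), $q(S)=1$, so $h$ is the Albanese fibration. Finally, $S$ has no rational curves, $p_g>0$ and $K_S^2>0$, so it is minimal of general type. ∎

**Proof of Theorem A(2).** Consider the following automorphisms of $Y$:

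$$\rho(s,w,x,z)=(\zeta s,\,w,\,\zeta^2x,\,\zeta^2z),\qquad \iota_\pm(s,w,x,z)=(s,\,-w,\,x,\,\pm z).$$

They commute. Pull-back by them multiplies the $e_i$ and the form $\theta=ds/w$ by these scalars:

| | $e_1$ | $e_2$ | $e_3$ | $\theta$ |
|---|---|---|---|---|
| $\rho$ | $\zeta$ | $1$ | $1$ | $\zeta$ |
| $\iota_+$ | $1$ | $1$ | $-1$ | $-1$ |
| $\iota_-$ | $-1$ | $-1$ | $-1$ | $-1$ |

Let $G$ be $\langle\rho\rangle$, $\langle\rho,\iota_+\rangle$ or $\langle\rho,\iota_-\rangle$, and let $U=\langle e_1,e_2,e_3\rangle$. Then $\dim U^G$ is $2$, $1$ or $0$ respectively. In all three cases $(U\otimes\theta)^G=0$, because $\rho$ has eigenvalues $\zeta^2,\zeta,\zeta$ on $U\otimes\theta$.

The group $G$ acts faithfully on $\Gamma$ and fixes the origin, so it commutes with multiplication by $n$. It therefore acts on the base change $Y_n$ of $Y$ by $[n]:\Gamma\to\Gamma$. The Hodge bundle of $Y_n$ is, equivariantly, $[n]^*W_3\oplus(U\otimes\mathcal O_\Gamma)$.

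Let $S$ resolve $Y_n/G$, and let $h:S\to\Gamma/G=\mathbb P^1$ be the induced fibration of genus 4. By (1) and (2), $q(S)=\dim U^G$. By (2), $h_*\omega_S=N\oplus N'$, where $N$ is the line bundle coming from $[n]^*W_3$ and

$$H^0(N')=(U\otimes\theta)^G=0.$$

The map $\Gamma\to\Gamma/G$ has three branch points, so (3) gives $\deg N\ge 2n^2/|G|-3$. Thus $p_g(S)\to\infty$, and for large $n$ the canonical map is composed with $h$.

Since $p_g\ge2$, the Kodaira dimension of $S$ is at least 1. If it were 1, the canonical map would be composed with a fibration of genus 1. So $S$ is of general type, and we take its minimal model. ∎

## 5. The second family, and degree five

Let $t$ be a coordinate on $\mathbb P^1$ and put $u=t^3$. Define

$$\alpha=u(x-1)-(x+2),\qquad \beta=u(x-1)-(2x+1),$$

$$\mu=u(x-1)-(x+1),\qquad R=u(x^3-1)-(x+1)^3.$$

Expanding in powers of $u$ verifies the identities

$$\mu^3=R+u(x-1)\alpha\beta,\qquad x^3\alpha=\beta+(x-1)R. \tag{7}$$

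Let $Z\to\mathbb P^1_t$ be the relatively minimal fibration with general fibre

$$C:\quad y^3=F,\qquad F=(x-1)\,\alpha\,\beta\,R.$$

For general $t$ the sextic $F$ has six distinct roots (see Step 3), and none of them is $0$ or the root of $\mu$. So $C$ has genus 4, with holomorphic forms $dx/y$ and $x^i\,dx/y^2$ for $0\le i\le2$. Let $\sigma$ be the automorphism $y\mapsto\zeta y$.

**Proposition 5.** The Hodge bundle of $Z$ is $\mathcal O^2\oplus A_1\oplus A_2$, with $A_1\cong\mathcal O(2)$ and $A_2\cong\mathcal O(3)$. On a general fibre, $A_1$ and $A_2$ are spanned by

$$\omega_1=\frac{dx}{y},\qquad \omega_2=\frac{(x-1)\mu\,dx}{y^2}.$$

The automorphism $\sigma$ preserves the three summands and acts on $\mathcal O^2$ by a nontrivial scalar.

*Proof.* **Step 1: two maps to an elliptic curve.** Let $E$ be the elliptic curve $Q^3=P(1-P)$, with holomorphic form $\eta=dP/Q^2$. By (7), the formulas

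$$\varphi_1=\Big(\frac{R}{\mu^3},\ \frac{ty}{\mu^2}\Big),\qquad \varphi_2=\Big(\frac{x^3\alpha}{\beta},\ -\frac{xy}{\beta}\Big)$$

define morphisms $Z\to E$. On $C$ they have degrees 3 and 4. Put

$$q_1=(u-1)x^2-4x-(u+1),\qquad q_2=\alpha\beta-x.$$

With primes denoting derivatives in $x$, we have $R'\mu-3R\mu'=-3uq_1$ and $\alpha'\beta-\alpha\beta'=-3$. Hence on $C$

$$\varphi_1^*\eta=-3t\,q_1\frac{dx}{y^2},\qquad \varphi_2^*\eta=3q_2\frac{dx}{y^2}.$$

At $u=0$ we have $q_1=-(x^2+4x+1)$ and $q_2=2(x+1)^2$. So $q_1$ and $q_2$ are independent for general $t$. Lemma 1 splits the Hodge bundle as $\mathcal O^2\oplus A$, and $\sigma$ acts on $\mathcal O^2$ by $\zeta^{-2}$.

**Step 2: the complement $A$.** The form $\omega_1$ is orthogonal to both $\varphi_i^*\eta$, since it has a different $\sigma$-eigenvalue.

The form $\omega_2$ is orthogonal to $\varphi_i^*\eta$ if and only if its trace under $\varphi_i|_C$ vanishes. This trace is holomorphic on $E$, so it equals $\lambda_i\eta$ for a constant $\lambda_i$. The constant is the sum of the values of $\omega_2/\varphi_i^*\eta$ over any unramified fibre of $\varphi_i|_C$.

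For $\varphi_1$ take the fibre over the point $P=\infty$. It consists of the three points where $\mu=0$. There $q_1=-2(u+1)/(u-1)\ne0$, so $(x-1)\mu/q_1$ vanishes. Hence $\lambda_1=0$.

For $\varphi_2$ take the fibre over the point $P=0$. It consists of the three points with $x=0$ and the one point with $\alpha=0$. At $x=0$ the function $(x-1)\mu/q_2$ equals $1/(u+2)$. Where $\alpha=0$ we have $x=(u+2)/(u-1)$, $\mu=1$ and $q_2=-x$, so the function equals $-3/(u+2)$. The four values sum to zero. Hence $\lambda_2=0$.

So $\omega_1,\omega_2$ span the general fibre of $A$. They are $\sigma$-eigenvectors with different eigenvalues. Therefore $A$ is $\sigma$-invariant and splits as $A_1\oplus A_2$.

**Step 3: the branch curve.** In $\mathbb P^1_x\times\mathbb P^1_u$ the curve $F=0$ is the union of the line $x=1$ and the graphs of

$$u_\alpha=\frac{x+2}{x-1},\qquad u_\beta=\frac{2x+1}{x-1},\qquad u_R=\frac{(x+1)^3}{x^3-1}.$$

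All four components pass through $(1,\infty)$. Moreover

$$u_\beta-u_\alpha=1,\qquad u_\alpha-u_R=\frac1{x^3-1},\qquad u_\beta-u_R=\frac{x^3}{x^3-1}.$$

So the only other singular points are $(\infty,1)$ and $(0,-1)$. At each of them two smooth branches have contact of order 3. The curve meets the lines $u=0$ and $u=\infty$ transversally, except at $(-1,0)$ and $(1,\infty)$.

Now substitute $u=t^3$. We get a reduced curve of bidegree $(6,9)$ in $\mathbb P^1_x\times\mathbb P^1_t$, with exactly the following singularities:

- an ordinary triple point at $(-1,0)$, with equation $(x+1)^3=t^3(x^3-1)$;
- six points, over $u=\pm1$, where two smooth branches have contact of order 3;
- the point $(1,\infty)$.

At the last point put $\xi=x-1$ and $\tau=1/t$. The four branches are

$$\xi=0,\qquad \xi=\frac{3\tau^3}{1-\tau^3},\qquad \xi=\frac{3\tau^3}{1-2\tau^3},\qquad \xi=\tfrac83\tau^3+\cdots.$$

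The second and third have contact of order 6, and all other pairs have contact of order 3. The curve $\mu=0$ passes through all eight singular points. At the last one it is $\xi=2\tau^3/(1-\tau^3)$.

A log resolution of $F=0$ needs one, three and six successive blow-ups at the three kinds of points. For an exceptional divisor $D$, let $a_D$ be one plus its coefficient in the relative canonical divisor. Put $h_0=(x-1)\mu$. The orders of local equations along the exceptional divisors are as follows.

| point | $(a_D,\ \operatorname{ord}_DF)$ | $\operatorname{ord}_Dh_0$ |
|---|---|---|
| triple point | $(2,3)$ | $\ge1$ |
| contact points | $(2,2),(3,4),(4,6)$ | $\ge1$ |
| $(1,\infty)$ | $(2,4),(3,8),(4,12),(5,14),(6,16),(7,18)$ | $2,4,6,6,6,6$ |

**Step 4: the degrees.** Let $j\in\{1,2\}$ and let $h(x,t)$ be a rational function. By the integrability criterion, $h\,dx\wedge dt/y^j$ is holomorphic on $Z$ if and only if two conditions hold. First, $h$ is a polynomial of bidegree at most $(2j-2,\,3j-2)$. Second, regarding $h$ as a section of $\mathcal O(2j-2,3j-2)$,

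$$a_D+\operatorname{ord}_Dh-\tfrac j3\operatorname{ord}_DF>0 \tag{8}$$

for every $D$ in the table. This is the usual test for local integrability of $|h|^2|F|^{-2j/3}$ on a log resolution [La, §9.3.D].

Sections of $A_1(-2)$ correspond to $j=1$ and $h=r(t)$, where $r$ must be a polynomial of degree at most 1. The number $a_D-\frac13\operatorname{ord}_DF$ is positive except for the pair $(4,12)$, where it is zero. So (8) says that $r$, as a section of $\mathcal O(1)$, vanishes at $t=\infty$. Hence $h^0(A_1(-2))=1$ and $\deg A_1=2$.

Sections of $A_2(-2)$ correspond to $j=2$ and $h=r(t)h_0$. The polynomial $h_0$ has bidegree $(2,3)$ and no factor depending only on $t$. So $r$ must again be a polynomial of degree at most 1. By the table, (8) holds for every such $r$. Hence $h^0(A_2(-2))=2$ and $\deg A_2=3$. ∎

**Proof of Theorem B for $d=5$.** On a general fibre,

$$\frac{\omega_1}{\omega_2}=\frac{y}{(x-1)\mu}.$$

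This function has simple poles at the three points where $\mu=0$, a double pole at the point where $x=1$, and no other poles. So it has degree 5. Apply Proposition 2 with $(a_1,a_2)=(2,3)$. ∎

**Remark.** In both cases of Theorem B, the pencil cut on a general fibre has base points. They are the three points $z=0$ when $d=3$, and the point $x=1$ when $d=5$. These points sweep out a fixed part of the canonical system, which is how the examples avoid the smoothness hypothesis of [MPP].
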